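\documentclass[a4paper,leqno,12pt]{amsproc}
\usepackage{amssymb,fullpage}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfnz}[teo]{Definition}
\newtheorem{prob}[teo]{Problem}
\numberwithin{equation}{section}

\def\div{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\Ric{\mathrm{Ric}}
\def\R{\mathbb R}
\def\SS{\mathbb S}
\def\ZZ{\mathbb Z}
\def\cS{\mathcal S}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cQ{\mathcal Q}

\begin{document}

\title{Compact Ricci Solitons -- The Odd Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact five--dimensional Ricci solitons which are not Einstein, answering a question of Eminenti, La Nave and Mantegazza. There are infinitely many on each closed simply connected 5--manifold whose second homology group is free of rank at least two.\\
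We also find irreducible examples in every higher odd dimension. This determines the dimensions in which all compact Ricci solitons are trivial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{dfnz}
A complete Riemannian $n$--manifold $(M,g)$ is a {\em Ricci soliton} if
\begin{equation}\label{soliton}
\Ric+\tfrac12\cL_Vg=\lambda g
\end{equation}
for some vector field $V$ and some constant $\lambda$. We call it {\em shrinking} if $\lambda>0$, {\em trivial} if $g$ is Einstein, and {\em irreducible} if its universal covering is not a Riemannian product.
\end{dfnz}

On a compact manifold $V$ can be taken to be a gradient, by Perelman~\cite{perel}, and a nontrivial soliton is shrinking. We always normalize $\lambda=2$.

Eminenti, La Nave and Mantegazza~\cite{elm} proved that a compact soliton with zero Weyl tensor is trivial. For $n\leq3$ no curvature hypothesis is needed, as shown earlier by Hamilton~\cite{ham} and Ivey~\cite{ivey}. For $n=4$ and $n\geq6$ some hypothesis is necessary, because of the K\"ahler solitons of Koiso~\cite{koiso} and Cao~\cite{cao} and their products with spheres. The remaining case $n=5$ is posed as an open problem in~\cite{elm}. Neither K\"ahler geometry nor products can give an example there.

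Further K\"ahler solitons were found in~\cite{wz,dw}, while the numerical search of Dancer, Hall and Wang~\cite{dhw} recovered known metrics. Very recently Buttsworth and Wood~\cite{bw} obtained, with a computer--assisted proof, a compact nontrivial irreducible soliton which is not K\"ahler. It has dimension eight. To our knowledge, no compact nontrivial irreducible soliton of odd dimension was known.

\begin{teo}\label{five}
Let $M$ be a closed simply connected 5--manifold with $H_2(M,\ZZ)$ free of rank at least two, for instance a connected sum of two or more copies of $\SS^2\times\SS^3$. Then $M$ carries infinitely many pairwise nonhomothetic, nontrivial, irreducible, shrinking Ricci solitons.
\end{teo}

\begin{teo}\label{odd}
In every odd dimension $n\geq7$ there are infinitely many pairwise nonhomothetic, compact, simply connected, nontrivial, irreducible, shrinking Ricci solitons.
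\end{teo}

The examples of Koiso and Cao cover the even dimensions $n\geq4$, so the range of the triviality theorem is now known exactly.

\begin{cor}
All compact $n$--dimensional Ricci solitons are trivial if and only if $n\leq3$. The same holds if one considers only irreducible solitons.
\end{cor}

Both constructions start from the product of the teardrop orbifold soliton~\cite{ham,wu} with an Einstein manifold. We twist it slightly into a smooth, very collapsed manifold. One obstruction prevents us from correcting the twisted metric to a soliton. It has the form $s^2=c$, where $s$ is a warping parameter and $c$ is determined by the geometry. For $n\geq7$ a suitable twist gives $c>0$. For $n=5$ we make $c$ positive by replacing some short circles with small Schwarzschild spaces. No computer is used.

Several ingredients have earlier sources. Obstructions to deforming solitons were studied by Podest\`a and Spiro~\cite{ps}, Kr\"oncke~\cite{kr}, and Sun and Zhu~\cite{sz}. Collapsing families of torus bundles appear in the Einstein metrics of Wang and Ziller~\cite{wzi}. Filling short circles with black hole metrics is the idea of Anderson's Dehn filling~\cite{and}, see also Bamler~\cite{bam}. Small black holes were glued under balancing conditions by Hintz~\cite{hintz}. Four--dimensional analogues of Proposition~\ref{schw} are in~\cite{lr,many}, and related results on static perturbations in higher dimension are in~\cite{ik}.

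\section{General Computations}

For a metric $g$, a function $f$, a symmetric 2--tensor $h$ and a 1--form $\alpha$ we set $\Delta_f=\Delta-\nabla_{\nabla f}$ and
\begin{align*}
\cS(g,f)&=\Ric+\nabla^2f-2g, & (Lh)_{ij}&=\Delta_fh_{ij}+2\mathrm R_{ikjl}h^{kl},\\
\cB h&=\div h-\tfrac12d\tr h, & (\cD\alpha)_{ij}&=\tfrac12(\nabla_i\alpha_j+\nabla_j\alpha_i).
\end{align*}
The operator $L$ is symmetric for the measure $e^{-f}dV$. We write $E=\cS(g,f)$ and $E\circ h=(Eh+hE)/2$. The following facts come from the standard formulas in~\cite[Chapters~1 and~9]{besse}.
\begin{itemize}
\item The derivative of $\cS$ with respect to the metric is
\begin{equation}\label{lin}
\cS'(h)=-\tfrac12Lh+\cD\bigl(\cB h-h(\nabla f,\cdot)\bigr)+E\circ h.
\end{equation}
\item If $V=\nabla f-(\cB h)^\sharp$ is computed with $g$, then
\begin{equation}\label{gauge}
\Ric(g+h)+\tfrac12\cL_V(g+h)-2(g+h)=E-\tfrac12Lh+E\circ h+\cQ(h),
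\end{equation}
where $\cQ(h)$ is a sum of contractions of $h\otimes\nabla^2h$ and $\nabla h\otimes\nabla h$, with coefficients smooth in $h$. This is a form of DeTurck's trick.
\item Let $H$ be a Killing field on $N$, let $A$ be a 1--form on $B$ and $\Omega=dA$. Give $B\times N$ the connection metric with horizontal vectors $v+A(v)H$. If $f=f_B+f_N$ with $Hf_N=0$, the horizontal, vertical and mixed parts of $\cS$ are
\begin{equation}\label{kk}
\begin{gathered}
\cS(g_B,f_B)-\tfrac12|H|^2\Omega_{ac}\Omega_b{}^c,\qquad
\cS(g_N,f_N)+\tfrac14\Omega_{ab}\Omega^{ab}H^\flat\otimes H^\flat,\\
\tfrac12e^{f_B}\div(e^{-f_B}\Omega)\otimes H^\flat.
\end{gathered}
\end{equation}
\item If $\dim N=n-2$ and $\Ric_N=2g_N$, then
\begin{multline}\label{warp}
\cS\bigl(g_B+e^{2\phi}g_N,\,f_B+(n-2)\phi\bigr)\\
=\cS(g_B,f_B)-(n-2)d\phi^2+(2e^{-2\phi}-2-\Delta_{f_B}\phi)e^{2\phi}g_N.
\end{multline}
\end{itemize}

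\subsection{The Teardrop}

For $c\in(0,1)$ the concave function $U(x)=4(x+1-ce^x)$ has two zeros $x_-<0<x_+$, and $U'=U-4x$. Given $\mu>1$, exactly one value of $c$ gives $x_+=-\mu x_-$, and it is smooth in $\mu$. Indeed, the condition on $v=-x_-\in(0,1)$ is
$$
\log\frac{1+\mu v}{1-v}-(1+\mu)v=0,
$$
and the left side vanishes at $0$, decreases until $v=1-1/\mu$, then increases to $+\infty$. On $[x_-,x_+]\times\R/2\pi\ZZ$ we consider
$$
g_\mu=\frac{dx^2}{U}+\frac{U}{4x_+^2}\,d\theta^2,\qquad f=x.
$$
As $U'(x_\pm)=-4x_\pm$, this metric closes smoothly at $x_+$ with polar angle $\theta$, and at $x_-$ with polar angle $\theta/\mu$. For $\mu=2$ we get a compact orbifold $(\Sigma,g_\Sigma)$ with one cone point of order two. The area element is a constant multiple of $dx\,d\theta$.

\begin{prop}
The curvature of $g_\mu$ is $K=2ce^x$, and
\begin{equation}\label{t1}
\nabla^2x=(2-K)g_\mu,\qquad\Delta_fx=-4x,\qquad\Delta_fK+2K^2=4K,
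\end{equation}
\begin{equation}\label{t2}
\int_{x_-}^{x_+}x^3e^{-x}\,dx=\frac12\int_{x_-}^{x_+}xUe^{-x}\,dx>0.
\end{equation}
In particular $\cS(g_\mu,x)=0$.
\end{prop}
\begin{proof}
Equations~\eqref{t1}: use $K=-U''/2$, $\nabla^2x=U'g_\mu/2$ and $|\nabla x|^2=U$.

\smallskip\noindent
Relation~\eqref{t2}: the function $w=Ue^{-x}/4=(1+x)e^{-x}-c$ vanishes at $x_\pm$ and has $w'=-xe^{-x}$, so the equality is an integration by parts. For $x>0$ we have $w(x)-w(-x)=2(x\cosh x-\sinh x)>0$. Hence the superlevel sets of $w$ in $[x_-,x_+]$ are intervals with positive midpoint, and $\int xw\,dx>0$.
\end{proof}

\subsection{The Product with an Einstein Manifold}

Let $N^{n-2}$ be compact with $\Ric_N=2g_N$. Then $X=\Sigma\times N$ is an orbifold soliton with $f=x$, on which we put $(h,h')=\int_X\langle h,h'\rangle e^{-x}dV$. We fix a nonzero smooth function $\chi_0(x)\geq0$ with compact support in $(x_-,0)$ and define
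$$
\omega_1=xg_N,\qquad\omega_2=\nabla^2x,\qquad\zeta_1=\chi_0\,xg_N,\qquad\zeta_2=\cD(\chi_0\,dx).
$$

\begin{prop}
The following formulas hold on $X$,
\begin{equation}\label{p1}
L\omega_1=L\omega_2=0,\qquad\div(e^{-x}\omega_1)=0,
\end{equation}
\begin{equation}\label{p2}
(\zeta_1,\omega_1)>0,\qquad(\zeta_2,\omega_2)>0,\qquad(\zeta_1,\omega_2)=(\zeta_2,\omega_1)=0.
\end{equation}
Moreover, with $f_s=(1+(n-2)s)x$ and $E_1=4x^2g_N-(n-2)dx^2$,
\begin{equation}\label{p3}
\cS(g_\mu+e^{2sx}g_N,f_s)=s^2E_1+O(s^3),\qquad(E_1,\omega_1)>0.
\end{equation}
\end{prop}
\begin{proof}
Equations~\eqref{p1}: for a function $u$ on $X$,
\begin{equation}\label{blocks}
L(ug_\Sigma)=(\Delta_fu+2Ku)g_\Sigma,\qquad L(ug_N)=(\Delta_fu+4u)g_N,
\end{equation}
and we apply~\eqref{t1}. The divergence vanishes because $\nabla x$ is tangent to $\Sigma$.

\smallskip\noindent
Relations~\eqref{p2}: only the second is not pointwise evident. It follows by integrating by parts, since $\div(e^{-x}\omega_2)=-2e^{-x}dx$.

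\smallskip\noindent
Relations~\eqref{p3}: take $\phi=sx$ in~\eqref{warp}, then use~\eqref{t1} and~\eqref{t2}.
\end{proof}

\begin{prop}\label{kerX}
Let $N$ be the unit sphere $\SS^3\subset\mathbb C^2$, with Hopf field $H=iz$, and let $p\geq2$ be an integer. Every solution of $Lh=0$ on $X$ invariant under $\xi=p\,\partial_\theta+H$ is a combination of $\omega_1$ and $\omega_2$.
\end{prop}
\begin{proof}
The operator $L$ preserves the mixed tensors, the tracefree tensors along $\Sigma$ and the tracefree tensors along $\SS^3$. On these it equals $\Delta_f$, $\Delta_f-2K$ and $\Delta_f-2$, respectively. Since $K>0$, no nonzero mixed tensor is parallel, and integration by parts shows that these three parts of $h$ vanish.

There remain the two scalar operators in~\eqref{blocks}. On $\Sigma$ both have largest eigenvalue $4$, with positive eigenfunctions $K$ and $1$. The eigenvalues of $\Delta$ on $\SS^3$ are $0,-3,-8,\dots$, so only spherical harmonics of degree zero or one can occur. Those of degree one have weight $\pm1$ under $H$, which is not a multiple of $p$, so invariance excludes them. Therefore $u$ is constant on $\SS^3$ and, again by invariance, depends only on $x$.

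For two such solutions of the same equation, $Ue^{-x}(u_1u_2'-u_2u_1')$ is constant and vanishes at $x_+$. Thus each equation has a one--dimensional space of solutions.
\end{proof}

\section{Compact Ricci Solitons of Dimension Five}\label{sec5}

Here $N=\SS^3$. We fix integers $m\geq1$, $p\geq2$ and a rectangle of parameters
$$
(\sigma,t)\in[0,\sigma_0]\times[t_1,t_2],\qquad0<t_1<t_2<x_+.
$$
The values of $p,\sigma_0,t_1,t_2$ will be chosen at the end. The integer $k$ is large, $s=\sigma/k$, and all constants are independent of $k,\sigma,t$.

\subsection{Collapsed Sphere Bundles}

Let $k_1=k$, $k_2=2k+p$ and $\mu=k_2/k_1$. Let $Y_k$ be the quotient of $\SS^3\times\SS^3$ by the free circle action
$$
(w_1,w_2,z)\mapsto(e^{ik_1\phi}w_1,e^{ik_2\phi}w_2,e^{i\phi}z).
$$
It is an $\SS^3$--bundle over $\SS^2$. With $\vartheta_i=\arg w_i$ and the endpoints $x_\pm$ belonging to $\mu$, we set
\begin{gather*}
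x=x_+|w_1|^2+x_-|w_2|^2,\qquad d\theta=d\vartheta_2-\mu\,d\vartheta_1,\\
A=(1-\varphi)\frac{d\vartheta_1}{k_1}+\varphi\,\frac{d\vartheta_2}{k_2},\qquad
\varphi=\frac{e^{x_+}-e^x}{e^{x_+}-e^{x_-}}.
\end{gather*}
The tensors $g_\mu$ and $\widehat g=|dz-iAz|^2$ are smooth and invariant, and they annihilate the generator of the action. So
$$
g_{k,s}=g_\mu+e^{2sx}\,\widehat g
$$
is a smooth metric on $Y_k$.

The slices $\{w_1>0\}$ and $\{w_2>0\}$ are products of a disc with $\SS^3$. They are coverings of the open sets $\{w_1\neq0\}$ and $\{w_2\neq0\}$ of $Y_k$, and we use them as {\em charts}. On the first one $\theta=\vartheta_2$, and the transition map is
$$
(w_1,w_2,z)\mapsto(e^{-i\theta/\mu}w_1,|w_2|,e^{-i\theta/k_2}z).
$$
As $k\to\infty$ the metrics and the transition maps converge smoothly to those of the orbifold $X=\Sigma\times\SS^3$.

In each chart $A=\varepsilon A_0$, where $dA_0$ is $e^x$ times the area form of $g_\mu$ and $k\varepsilon$ has a limit independent of $p$. The tensor $\cS(g_{k,s},f_s)$ is a smooth function of $(\mu,s,\varepsilon)$. It vanishes at $s=\varepsilon=0$ together with its first derivatives, by~\eqref{p3} and by~\eqref{kk}, since $e^{-x}dA_0$ is parallel. Hence
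\begin{equation}\label{bulk}
k^2\cS(g_{k,s},f_s)\to\sigma^2E_1+\sigma E_2+E_3
\end{equation}
smoothly, for two tensors $E_2,E_3$ on $X$ which {\em do not depend on $p$}.

Let $\xi=p\,\partial_{\vartheta_2}+H$. On the first chart it generates a free circle action of period $2\pi$, whose subgroup $\ZZ_k$ is the deck group. Its length is a function of $x$, and
\begin{equation}\label{ell}
|\xi|^2\to\ell(x)^2:=1+\frac{p^2U(x)}{4x_+^2}.
\end{equation}
We denote by $\Gamma$ the compact group of isometries generated by the flow of $\xi$, the conjugation $(w,z)\mapsto(\bar w,\bar z)$, and the maps $z_1\mapsto-z_1$ and $w_2\mapsto e^{2\pi i/m}w_2$.

\subsection{Inserting Schwarzschild Spaces}

The Riemannian Schwarzschild space is $Z=\R^2\times\SS^3$ with the complete Ricci flat metric
$$
g_Z=(1-r^{-2})d\tau^2+\frac{dr^2}{1-r^{-2}}+r^2g_{\SS^3},\qquad r\geq1,\quad\tau\in\R/2\pi\ZZ.
$$
We use coordinates $y\in\R^4$, $|y|\geq1/2$, with $r=|y|+1/(4|y|)$ and $\nu=y/|y|\in\SS^3$. Setting $g_e=d\tau^2+|dy|^2$, we have
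\begin{equation}\label{asym}
g_Z=g_e+|y|^{-2}\Pi+O(|y|^{-4}),\qquad\Pi=\tfrac12|dy|^2-d\tau^2=\tfrac12g_e-\tfrac32d\tau^2.
\end{equation}
All such expansions can be differentiated. On $Z$ we take $f=0$. The next result is proved in Appendix~\ref{appA}.

\begin{prop}\label{schw}
For each $v\in\R^4$ there is a unique harmonic function $u_v=\langle v,y\rangle+O(r^{-2})$ on $Z$. The $\partial_\tau$--invariant solutions of $Lh=0$ with $|h|=O(r^{-1})$ are exactly the tensors $\nabla^2u_v$.
\end{prop}

We put $\omega_3=\nabla^2u_{(1,0,0,0)}$. The Christoffel symbols of~\eqref{asym} give
\begin{equation}\label{om3}
\omega_3=|y|^{-3}\Bigl(\nu_1d\tau^2+\tfrac12(dy_1\otimes d|y|+d|y|\otimes dy_1)-\tfrac12\nu_1|dy|^2\Bigr)+O(|y|^{-4}).
\end{equation}

Let $q$ be the point of the first chart with $x=t$, $\theta=0$, $z=(0,1)$, and let $\beta=|\xi(q)|/k$. The $\Gamma$--orbit of $q$ in $Y_k$ consists of $m$ circles of length $2\pi\beta$. We identify $\xi(q)^\perp$ with $\R^4$, taking the first axis along $\nabla x$. This axis is the only direction fixed by both the conjugation and $z_1\mapsto-z_1$.

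We give coordinates $(\tau,y)$, with $\tau\in\R/2\pi\beta\ZZ$, to the point obtained by flowing $\exp_qy$ along $\xi/|\xi(q)|$ for time $\tau$. For a small fixed $\delta$, the tube $\{|y|<3\delta\}$ and its images under $\Gamma$ are $m$ disjoint embedded tubes contained in $\{x>0\}$. In these coordinates
\begin{equation}\label{taylor}
g_{k,s}=g_e+g_1+O(|y|^2),\qquad g_1=2\ell_1y_1\,d\tau^2+\sum c_{ij}y_j\,d\tau\,dy_i,
\end{equation}
with $\ell_1=\partial_{y_1}\log|\xi|(q)$ and bounded constants $c_{ij}$.

Let $g_\beta$ be the metric $\beta^2g_Z$ in the coordinates of $Z$ multiplied by $\beta$, so that
$$
g_\beta=g_e+\beta^2|y|^{-2}\Pi+O(\beta^4|y|^{-4}).
$$
Fix a cutoff function $0\leq\chi\leq1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In the tube we replace $(g_{k,s},f_s)$ with
\begin{align*}
G&=g_e+\chi(|y|/\delta)(g_\beta-g_e)+\bigl(1-\chi(|y|/\beta)\bigr)(g_{k,s}-g_e),\\
F&=f_s(q)+\bigl(1-\chi(|y|/\beta)\bigr)(f_s-f_s(q)).
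\end{align*}
The metric $G$ closes smoothly at $|y|=\beta/2$, as $g_\beta$ does. Doing this in all the tubes, we get a closed manifold $M_k$, obtained from $Y_k$ by surgery on $m$ circles. An element of $\Gamma$ preserving a tube acts there by $(\tau,y)\mapsto(\pm\tau+\tau_0,Oy)$ with $O$ orthogonal. So $\Gamma$ acts on $M_k$ preserving $G$ and $F$. From now on all tensors are $\Gamma$--invariant.

Let $\rho=\min\{|y|,\delta\}$ in the tubes and $\rho=\delta$ elsewhere, so that $\rho\geq\beta/2$. Near each point the metric $G$ has uniformly bounded geometry at scale $\rho$, provided we work in the charts and unwrap $\tau$ where $|y|\geq\beta$. On balls of radius a small multiple of $\rho$ in these local coverings we take H\"older seminorms, and we define
$$
\|h\|_{l,d}=\sum_{i=0}^l\sup\rho^{d+i}|\nabla^ih|+\sup\rho^{d+l+1/2}[\nabla^lh]_{1/2}.
$$

We now estimate $E=\cS(G,F)$. Where $\rho=\delta$ it is $O(k^{-2})$, by~\eqref{bulk}. Where $\rho\leq2\beta$, both $G-g_\beta$ and $F-f_s(q)$ are $O(\beta)$ in scale invariant norms, so $E=O(\beta^{-1})$. In between, $G$ is $g_e$ plus the two perturbations $g_\beta-g_e=O(\beta^2\rho^{-2})$ and $g_{k,s}-g_e=O(\rho)$. There, both $\Ric(G)-\Ric(g_\beta)-\Ric(g_{k,s})$ and the change in $\nabla^2f_s-2g_{k,s}$ are $O(\beta^2\rho^{-3})$. Derivatives are estimated in the same way, hence
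\begin{equation}\label{err}
\|E\|_{0,3}\leq Ck^{-2}.
\end{equation}

\subsection{Solving the Equation up to Two Obstructions}

On $M_k$ we set $T=\chi_0\nabla x$, $\zeta_1=\chi_0x\widehat g$ and $\zeta_2=\frac12\cL_TG$. These vanish on the tubes, and $\zeta_1,\zeta_2$ converge to their namesakes on $X$. We put $\zeta=\chi(|y|)\omega_3$ on $Z$, and let $\zeta_3$ be the covariant tensor equal to $\beta^{-1}\zeta$ on each inserted copy of $Z$. The norms $\|\zeta_i\|_{0,3}$ are bounded. Let $\mathcal H$ be the space of invariant $C^{2,1/2}$ symmetric tensors orthogonal to $\zeta_1,\zeta_2,\zeta_3$ in $L^2(e^{-F}dV)$.

Suppose that $k\to\infty$, that $(\sigma,t)$ converges, and that $\|h_k\|_{2,1}$ is bounded. Along a subsequence we have two limits in $C^2_{\rm loc}$.
\begin{itemize}
\item The {\em outer limit} $\overline h=\lim h_k$ is a $\xi$--invariant tensor on $X$ minus $m$ circles, with $\overline h=O(\rho^{-1})$ and $\nabla\overline h=O(\rho^{-2})$. The boundary of a tube of radius $\rho$ has area $O(\rho^3)$, so the circles contribute nothing to Green's formula for $\overline h$ and a smooth tensor.
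\item The {\em inner limit} $\widetilde h=\lim\beta^{-1}h_k$ is a $\partial_\tau$--invariant tensor on $Z$, with $\widetilde h=O(r^{-1})$, $\nabla\widetilde h=O(r^{-2})$ and $L\widetilde h=\lim\beta Lh_k$. Green's formula and~\eqref{om3} give $\int_Z\langle L\widetilde h,\omega_3\rangle=0$.
\end{itemize}
Notice also that $\|e_k\|_{0,3}\to0$ implies $\beta e_k\to0$ locally on $Z$.

\begin{prop}\label{linear}
For large $k$, the map $\mathbb L(h,a)=-\frac12Lh+\sum a_i\zeta_i$ is an isomorphism from $\mathcal H\times\R^3$ onto the invariant $C^{0,1/2}$ symmetric tensors, and
$$
\|h\|_{2,1}+|a|\leq C\|\mathbb L(h,a)\|_{0,3}.
$$
\end{prop}
\begin{proof}
As $L$ is elliptic and symmetric, $\mathbb L$ has index zero, so it is enough to prove the estimate. If it fails, there is a sequence with $k\to\infty$, $\|h_k\|_{2,1}+|a^k|=1$ and $\|\mathbb L(h_k,a^k)\|_{0,3}\to0$. We may assume that the parameters converge and that $a^k\to a$.

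The outer limit solves $\frac12L\overline h=a_1\zeta_1+a_2\zeta_2$ distributionally on all of $X$, so it is smooth. Pairing with $\omega_1,\omega_2$ and using~\eqref{p2}, we get $a_1=a_2=0$. Since $\overline h$ is orthogonal to $\zeta_1,\zeta_2$, Proposition~\ref{kerX} gives $\overline h=0$.

The inner limit solves $\frac12L\widetilde h=a_3\zeta$. Pairing with $\omega_3$ gives $a_3=0$. By Proposition~\ref{schw} and the $\Gamma$--invariance, $\widetilde h$ is a multiple of $\omega_3$. It is orthogonal to $\zeta$, hence zero.

Now $a^k\to0$, so $\|Lh_k\|_{0,3}\to0$. The scaled Schauder estimate
$$
\|h\|_{2,1}\leq C\bigl(\|Lh\|_{0,3}+\sup\rho|h|\bigr)
$$
yields points where $\rho|h_k|$ is bounded below by a positive constant. As both limits vanish, at these points $\rho\to0$ and $\rho/\beta\to\infty$. Rescaling there, we get a nonzero tensor on flat $\R\times(\R^4\setminus\{0\})$ whose components are harmonic, independent of $\tau$ and bounded by $C/|y|$. Such functions extend across $y=0$ and tend to zero at infinity, so they vanish. This is a contradiction.
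\end{proof}

For $g=G+h$ and $V=\nabla F-(\cB h)^\sharp+a_2T$, we consider the equation
\begin{equation}\label{modified}
\Ric(g)+\tfrac12\cL_Vg-2g+a_1\zeta_1+a_3\zeta_3=0.
\end{equation}
By~\eqref{gauge} it reads
\begin{equation}\label{fixed}
\mathbb L(h,a)+E=-E\circ h-\cQ(h)-\tfrac12a_2\cL_Th.
\end{equation}
On a ball of radius $C_1k^{-2}$ in $\mathcal H\times\R^3$, the right side has Lipschitz constant $O(1/k)$ with values in the norm $\|\cdot\|_{0,3}$. This follows from~\eqref{err}, the form of $\cQ$ and the bound $\rho^{-1}\leq Ck$. For $C_1$ large, Proposition~\ref{linear} and the contraction principle give a unique solution in this ball. For fixed $k$, the manifolds belonging to different $(\sigma,t)$ can be identified equivariantly so that all the data are continuous in $(\sigma,t)$. The fixed point is then continuous too. We have proved the following.

\begin{prop}\label{nonlinear}
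For large $k$, equation~\eqref{modified} has a solution with $\|h\|_{2,1}+|a|\leq Ck^{-2}$, where $a$ is continuous in $(\sigma,t)$. Moreover, $\|\mathbb L(h,a)+E\|_{0,3}\leq Ck^{-3}$.
\end{prop}

If $a_1=a_3=0$, then $g$ satisfies~\eqref{soliton}. It is smooth, because~\eqref{fixed} is a quasilinear elliptic system. We need not show that $\cB h=0$, as any vector field is allowed in~\eqref{soliton}.

\subsection{Computing the Obstructions}

\begin{prop}\label{obstr}
As $k\to\infty$, uniformly in $(\sigma,t)$,
\begin{align}
k^2a_1\,(\zeta_1,\omega_1)&\to6\pi^3m\,te^{-t}\ell(t)\bigl(\ell(t)^2-1\bigr)-(\sigma^2E_1+\sigma E_2+E_3,\omega_1),\label{o1}\\
\beta^{-2}a_3\int_Z\langle\zeta,\omega_3\rangle&\to2\pi^3\sqrt{U(t)}\,\frac{d}{dt}\log\bigl(\ell(t)^3e^{-t}\bigr).\label{o3}
\end{align}
\end{prop}
\begin{proof}
It suffices to identify the limits along subsequences on which the parameters, $k^2a$, the coefficients in~\eqref{taylor} and the rescaled solutions converge. We write $\ell=\ell(t)$.

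\smallskip\noindent
Formula~\eqref{o1}: let $\overline h$ be the outer limit of $k^2h$ and $\overline a=\lim k^2a$. Away from the circles, $k^2(G-g_{k,s})$ tends to the tensor $\gamma$ which equals $\ell^2\chi(|y|/\delta)|y|^{-2}\Pi$ in each tube. By~\eqref{bulk} and Proposition~\ref{nonlinear},
$$
-\tfrac12L\overline h+\overline a_1\zeta_1+\overline a_2\zeta_2+\sigma^2E_1+\sigma E_2+E_3+\cS'(\gamma)=0.
$$
We pair this with $\omega_1$ outside the tubes of radius $\varrho$ and let $\varrho\to0$. The terms with $\overline h$ and $\zeta_2$ give zero. By~\eqref{lin},
$$
\cS'(\gamma)=-\tfrac12L\gamma+\cD\alpha,\qquad\alpha=\cB\gamma-\gamma(\nabla x,\cdot).
$$
For the flat metric $\cB(|y|^{-2}\Pi)=0$, hence $\alpha=O(|y|^{-2})$. Since $\div(e^{-x}\omega_1)=0$, the term $\cD\alpha$ also gives zero.

For $L\gamma$ we use Green's formula. The derivative of $\gamma$ in the direction $-\nu$ is $2\ell^2\varrho^{-3}\Pi+O(\varrho^{-2})$. The boundary of each tube in $X$ has area asymptotic to $2\pi\ell\cdot2\pi^2\varrho^3$. Along the circle $\partial_\tau=\xi/\ell$ and $g_N(\xi,\xi)=1$, so by~\eqref{asym}
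$$
\langle\Pi,\omega_1\rangle=\tfrac32\,t\,(1-\ell^{-2}).
$$
Therefore
$$
(\cS'(\gamma),\omega_1)=-\tfrac12\,m\cdot8\pi^3\ell^3e^{-t}\cdot\tfrac32\,t\,(1-\ell^{-2})=-6\pi^3m\,te^{-t}\ell(\ell^2-1),
$$
which gives~\eqref{o1}.

\smallskip\noindent
Formula~\eqref{o3}: by~\eqref{taylor}, on compact subsets of $Z$ and in its own coordinates,
$$
\beta^{-2}G=g_Z+\beta\kappa+o(\beta),\qquad F=f_s(q)+\beta\psi+o(\beta).
$$
Here $\kappa=(1-\chi(|y|))g_1$ and $\psi=(1-\chi(|y|))f_1y_1$, with $f_1=\sqrt{U(t)}$ and the limit value $\ell_1=f_1\ell'(t)/\ell(t)$. Let $\widetilde h$ be the inner limit of $\beta^{-2}h$ and $\widetilde a_3=\lim\beta^{-2}a_3$. Dividing~\eqref{fixed} by $\beta$, we obtain
$$
-\tfrac12L\widetilde h+\widetilde a_3\zeta-\tfrac12L\kappa+\cD(\cB\kappa+d\psi)=0.
$$
We pair this with $\omega_3$ on $\{|y|\leq\varrho\}$ and let $\varrho\to\infty$. The first term gives zero. As $L\omega_3=0$ and $\div\omega_3=0$, the last two give integrals over the boundary, whose area is asymptotic to $4\pi^3\varrho^3$. There
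$$
\cB\kappa+d\psi=(f_1-\ell_1)dy_1+\mathrm{const}\cdot d\tau+o(1),
$$
and by~\eqref{om3}
\begin{align*}
\omega_3(\nu,\cdot)&=\tfrac12\varrho^{-3}dy_1+o(\varrho^{-3}),\\
\langle\nabla_\nu\kappa,\omega_3\rangle-\langle\kappa,\nabla_\nu\omega_3\rangle&=8\ell_1\nu_1^2\varrho^{-3}+o(\varrho^{-3}).
\end{align*}
The mean of $\nu_1^2$ on $\SS^3$ is $1/4$, so
$$
\widetilde a_3\int_Z\langle\zeta,\omega_3\rangle=4\pi^3\ell_1-2\pi^3(f_1-\ell_1)=2\pi^3(3\ell_1-f_1),
$$
which is~\eqref{o3}.
\end{proof}

\subsection{Proof of Theorem~\ref{five}}

By~\eqref{ell}, as $p\to\infty$,
$$
\frac d{dt}\log\bigl(\ell(t)^3e^{-t}\bigr)\to\frac{3U'(t)}{2U(t)}-1=\frac12-\frac{6t}{U(t)}.
$$
We choose $0<t_1<t_2<x_+$ so that this limit is positive at $t_1$ and negative at $t_2$. Next we fix $p$ so large that the right side of~\eqref{o3} has these same signs, and the right side of~\eqref{o1} is positive on $\{0\}\times[t_1,t_2]$. The latter is possible because $t_1>0$ and $E_3$ does not depend on $p$. Finally, as $(E_1,\omega_1)>0$, we fix $\sigma_0$ so that the right side of~\eqref{o1} is negative on $\{\sigma_0\}\times[t_1,t_2]$.

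For every large $k$, the function $a_1$ then has opposite signs on the sides $\sigma=0,\sigma_0$ of the rectangle, and $a_3$ has opposite signs on the sides $t=t_1,t_2$. By the Poincar\'e--Miranda theorem they have a common zero. It gives a soliton $g_k$ on $M_k$ with $\lambda=2$.

On $\{x<0\}$ the scalar curvature of $g_k$ converges to the nonconstant function $2K+6$, so $g_k$ is nontrivial. Its volume is $O(1/k)$ while $\lambda$ is fixed. Hence any infinite set of values of $k$ gives infinitely many homothety classes.

We now identify $M_k$. Surgery on a circle in a simply connected 5--manifold amounts to a connected sum with an $\SS^3$--bundle over $\SS^2$. So $M_k$ is simply connected and $H_2(M_k,\ZZ)=\ZZ^{m+1}$. By Smale~\cite{smale} and Barden~\cite{barden} there are exactly two closed 5--manifolds with these properties, one spin and one not. We show that both occur for infinitely many $k$.

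The bundle $TY_k\oplus\R^3$ is the quotient of $\SS^3\times\SS^3\times\mathbb C^4$, with weights $(k_1,k_2,1,1)$ on $\mathbb C^4$. Thus $Y_k$ is spin if and only if $k+p$ is even. If $k+p$ is odd, $M_k$ has a summand which is not spin.

Suppose that $k+p$ is even. The surgery circles are orbits of the action $(e^{i\phi}w_1,e^{2i\phi}w_2,z)$, which on $Y_k$ is the flow of $-\xi/k$, and their framings are invariant. On $\SS^3\times\SS^3$ an invariant frame traces the loop $\mathrm{diag}(e^{i\phi},e^{2i\phi},1,1)$, which is nontrivial in $\pi_1(SO(8))$. So this loop does not close up in the spin bundle of $Y_k$. The same is true of a rotation invariant frame in $\R^2\times\SS^3$. Hence the spin structures agree on $\SS^1\times\SS^3$, and $M_k$ is spin.

Finally, the factors of a product gradient soliton are solitons. If $g_k$ were a product, its compact simply connected factors would have dimensions two and three. Both would be Einstein with constant $2$, and so would $g_k$. As $m\geq1$ was arbitrary, the theorem is proved.\qed

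\section{The Higher Odd Dimensions}

Let $n=2j+3$ with $j\geq2$, and $B=\mathbb{CP}^1\times\mathbb{CP}^{j-1}$. The circle bundle $N\to B$ with Euler class $c_1(B)$ has a homogeneous Sasaki--Einstein metric. We rescale it to have $\Ric_N=2g_N$ and write $g_N=g_B+c_N\eta^2$, where $\eta$ is the connection form. The group $\Gamma=SU(2)\times SU(j)\times\mathbb T^2$ acts on $X=\Sigma\times N$, the torus rotating $\Sigma$ and the fibres of $N$.

\begin{prop}\label{kerN}
Every $\Gamma$--invariant solution of $Lh=0$ on $X$ is a combination of $\omega_1$ and $\omega_2$.
\end{prop}
\begin{proof}
Invariant functions depend only on $x$, so the mixed part and the part along $\Sigma$ are treated as in Proposition~\ref{kerX}.

The invariant metrics on $N$ are obtained by multiplying $g_N$ by constants $b_0,b_1,b_2$ along the fibre and the two factors of $B$. Their Ricci eigenvalues are
$$
r_0=\frac{2b_0}{j}\Bigl(\frac1{b_1^2}+\frac{j-1}{b_2^2}\Bigr),\qquad
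r_i=\frac2j\Bigl(\frac{j+1}{b_i}-\frac{b_0}{b_i^2}\Bigr),\quad i=1,2.
$$
An invariant symmetric tensor on $N$ has constant trace. Its divergence is a constant multiple of $\eta$ and is $L^2$--orthogonal to Killing fields, so it is zero. By~\eqref{lin}, the operator $L$ of $N$ acts on these tensors as the matrix $-2\,\partial r/\partial b$ at $b=(1,1,1)$. Its eigenvectors are $(1,1,1)$, $(0,j-1,-1)$ and $(2j,-1,-1)$, with eigenvalues $4$, $4-4/j$ and $-4-4/j$.

The coefficient of each eigenvector in $h$ is either zero or an eigenfunction of $-\Delta_f$ with that eigenvalue. On functions of $x$, the first two eigenvalues of $-\Delta_f$ are $0$ and $4$, by Sturm's theorem, since the eigenfunction $x$ has exactly one zero. So the part of $h$ along $N$ is a multiple of $xg_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
Let $\rho_1,\rho_2$ be the Ricci forms of the factors of $B$ and $\Omega=(j-1)\rho_1-\rho_2$. This form is parallel and orthogonal to $d\eta$, so its pullback to $N$ is coclosed. For an integer $p\geq1$, let $N'\to B$ be a circle bundle with a connection $\eta'$ of curvature $p\Omega$. Let $P_k=N'\times_B(N/\ZZ_k)$, a $\mathbb T^2$--bundle with connection $(\eta',k\eta)$.

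We form a closed manifold $M_k$ from $[x_-,x_+]\times P_k$ by collapsing the circle subgroup of slope $(k,1)$ at $x_+$ and that of slope $(2k,1)$ at $x_-$. The quotient of $\ZZ^2$ by these two vectors is $\ZZ_k$, and $\pi_1(M_k)$ is its further quotient by the Euler numbers of $N'$. We take $k$ to be a large prime, so that $M_k$ is simply connected.

Let $\varphi$ be the affine function of $e^x$ with $\varphi(x_+)=1$ and $\varphi(x_-)=1/2$. With $\Theta=\eta'/k$ and $s=\sigma/k$, we set $F=f_s$ and
$$
G=\frac{dx^2}U+\frac{U}{4x_+^2}\,\Theta^2+e^{2sx}\widehat g,\qquad
\widehat g=g_B+c_N\Bigl(\eta-\frac{\varphi}{k}\,\Theta\Bigr)^2.
$$
Locally over $B$ we unwrap the torus and write $\Theta=d\theta+(p/k)\alpha$ and $\eta=d\psi+\alpha_0$, where $d\alpha=\Omega$. Near $x_+$ we use the polar angle $\theta$ and the coordinate $\psi-\theta/k$. Near $x_-$ we use $\theta/2$ and $\psi-\theta/(2k)$. In these charts $G$ is smooth, and both $G$ and the infinitesimal action of $\Gamma$ converge to those of $X$. An invariant tensor is given by finitely many functions of $x$, so limits of invariant tensors are invariant tensors on $X$.

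In the charts, $E=\cS(G,F)$ is a smooth function of the three quantities $s$, $1/k$ and $p/k$. It vanishes to second order at the origin. For $s$ this is~\eqref{p3}. For $1/k$ it is~\eqref{kk} with base $\Sigma$ and fibre $N$, and for $p/k$ it is~\eqref{kk} with base $N$ and fibre $\Sigma$. Hence $k^2E\to\overline E$, a quadratic polynomial in $(\sigma,p)$. The coefficient of $\sigma^2$ is $E_1$. By~\eqref{kk} and~\eqref{t2}, the coefficient $E_4$ of $p^2$ satisfies
$$
(E_4,\omega_1)=-\frac{\Omega_{ab}\Omega^{ab}}{8x_+^2}\int_XxUe^{-x}\,dV<0.
$$
So we can fix $p$ such that $(\overline E,\omega_1)<0$ at $\sigma=0$, and then $\sigma_0$ such that $(\overline E,\omega_1)>0$ at $\sigma=\sigma_0$.

Propositions~\ref{linear} and~\ref{nonlinear} hold here with $\rho=1$ and without $\zeta_3,a_3$. Indeed, only the outer limit occurs in their proofs, and Proposition~\ref{kerN} replaces Proposition~\ref{kerX}. Pairing the limit equation with $\omega_1$ gives
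$$
k^2a_1(\zeta_1,\omega_1)\to-(\overline E,\omega_1).
$$
For large $k$, the continuous function $a_1$ therefore vanishes at some $\sigma\in(0,\sigma_0)$, and we get a soliton $g_k$. As before, it is nontrivial and its volume tends to zero.

Suppose that infinitely many $g_k$ are products. The projections onto a factor subconverge, in a chart, to a nontrivial parallel projection on $\Sigma\times N$. Both $\Sigma$ and the Sasakian manifold $N$ are nonflat and locally irreducible, so this projection gives the splitting $T\Sigma\oplus TN$. Then $g_k$ has a compact two--dimensional factor, which has constant curvature by~\cite{ham}. In the limit $K$ would be constant, which is false.
\end{proof}

\appendix

\section{The Linearized Equation on the Schwarzschild Space}\label{appA}

We prove Proposition~\ref{schw}. On $Z$ we have $\Delta r^{-c}=c(c-2)r^{-c-2}-c^2r^{-c-4}$, so
\begin{equation}\label{barrier}
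\Delta\bigl(r^{-2}-\tfrac13r^{-3}\bigr)\leq-r^{-5},\qquad\Delta r^{-1}\leq-2r^{-5},\qquad\Delta r^{-3}\leq3r^{-5}.
\end{equation}
In the coordinates $y$ one finds $\sqrt{\det g_Z}\,g_Z^{ij}=(1-|y|^{-4}/16)\delta^{ij}$, hence $\Delta y_i=O(r^{-5})$. Exhaustion with the first barrier gives $u_v$, which is unique by the maximum principle. Derivative bounds follow from interior estimates after unwrapping $\tau$.

As $Z$ is Ricci flat, $L\nabla^2u=\nabla^2\Delta u$, $\tr Lh=\Delta\tr h$ and $\div Lh=\Delta\div h$. Thus, by~\eqref{om3}, the tensors $\nabla^2u_v$ form a four--dimensional space of decaying solutions.

Conversely, let $h=O(r^{-1})$ be a $\partial_\tau$--invariant solution. The maximum principle gives $\tr h=0$ and $\div h=0$. Since $\Delta|h|\geq-Cr^{-5}$ weakly, the first barrier gives $h=O(r^{-2})$.

Let $e_0,e_1$ be the unit vectors along $\partial_\tau,\partial_r$, and let $e_i$, $i=2,3,4$, be an orthonormal frame along the spheres. The curvature operator is diagonal in this frame, with sectional curvatures
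$$
K_{01}=3r^{-4},\qquad K_{0i}=K_{1i}=-r^{-4},\qquad K_{ij}=r^{-4}.
$$
We put $P=h(e_0,e_0)$ and $Q=h(e_1,e_1)$. By rotational invariance, these are smooth functions on $Z$ which agree at $r=1$.

\smallskip\noindent
{\em Step 1: if $P=Q=0$, then $h=0$.} In this case $\sum_{i\geq2}h_{ii}=0$, so
$$
\mathrm R_{acbd}h^{ab}h^{cd}=\sum_{a\neq b}K_{ab}(h_{aa}h_{bb}-h_{ab}^2)\leq r^{-4}|h|^2.
$$
Therefore $\Delta|h|\geq-2r^{-4}|h|$ where $h\neq0$. By the second barrier and the strong maximum principle, the function $r|h|$, which tends to zero at infinity, cannot have a positive maximum.

This applies to the part of $h$ which is odd under $\tau\mapsto-\tau$. Hence $h$ is $O(2)$--invariant.

\smallskip\noindent
{\em Step 2: $P$ and $Q$ contain no spherical harmonics of degree $l\geq2$.} Let $b=\sqrt{1-r^{-2}}/r$ and $a=r^{-4}/b$, so that $\nabla_{e_0}e_1=ae_0$ and $\nabla_{e_i}e_1=be_i$. Let $S=-(P+Q)/3$, the mean of the $h_{ii}$, and let $D$ be the divergence along the spheres of the restriction of $h(e_1,\cdot)$ to them. The equations $(Lh)_{00}=0$, $(Lh)_{11}=0$ and $(\div h)_1=0$ are
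\begin{align*}
&\Delta P+2a^2(Q-P)+6r^{-4}(Q-S)=0,\\
&\Delta Q+2a^2(P-Q)-4bD-6b^2(Q-S)+6r^{-4}(P-S)=0,\\
&e_1Q+a(Q-P)+3b(Q-S)+D=0.
\end{align*}
Eliminating $S$ and $D$, we get
\begin{align}
&\Delta P+2a^2(Q-P)+r^{-4}(2P+8Q)=0,\label{sysP}\\
&\Delta Q+4b\,e_1Q+2(a^2+r^{-4})(P-Q)+r^{-2}(2P+8Q)=0.\label{sysQ}
\end{align}
The coefficient of $Q$ in~\eqref{sysP} and that of $P$ in~\eqref{sysQ} are positive.

For the rest of this step, $P(r)$ and $Q(r)$ denote the coefficients of a fixed real harmonic of degree $l\geq2$. Then $\Delta$ becomes $\Delta-l(l+2)r^{-2}$. Substitution shows that the pair $(r^{-2},1)$ solves the system for $l=2$, so it is a supersolution for all $l\geq2$.

By~\eqref{sysP}, $(\Delta-l(l+2)r^{-2})P=O(r^{-5})$ at infinity, and the third barrier gives $P=O(r^{-3})$. Thus $r^2P$ and $Q$ tend to zero. Suppose that $\Lambda=\sup\max\{r^2P,Q\}$ is positive. Then $P^*=\Lambda r^{-2}-P$ and $Q^*=\Lambda-Q$ form a nonnegative supersolution. Both are positive for large $r$, and one of them has a zero.

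A zero with $r>1$ contradicts the strong maximum principle for the corresponding inequality. At $r=1$ both functions would vanish. Add the first inequality to $r^2$ times the second. Since $a^2(r^2-1)=r^{-4}$ and
$$
\Delta(r^2Q^*)=r^2(\Delta Q^*+4b\,e_1Q^*)+Q^*\Delta r^2,
$$
we obtain $\Delta(P^*+r^2Q^*)\leq C(P^*+r^2Q^*)$ on $Z$. The strong maximum principle again gives a contradiction. Hence $P,Q\leq0$, and the same argument for $-h$ concludes the step.

\smallskip\noindent
{\em Step 3: a smooth $O(2)$--invariant solution of $Lh=0$, $\div h=0$ which vanishes at $r=1$ is zero.} No decay is assumed here. The tensor is real analytic. If it is nonzero, consider its first nonzero Taylor term in normal coordinates $w$ on the factor $\R^2$. This term has positive degree and is $O(2)$--invariant. For the flat metric in $w$, it is divergence free and has harmonic components.

A radial harmonic polynomial is constant. So the only candidates are a mixed tensor $w_a\alpha_i$, with $\alpha$ a 1--form on $\SS^3$, and a function on $\SS^3$ times $w_aw_b-\frac12|w|^2\delta_{ab}$. Neither is divergence free unless it vanishes.

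\smallskip\noindent
{\em Step 4: conclusion.} Let $h_0$ and $h_1$ be the isotypic components of $h$ for the trivial and the standard representation of $SO(4)$. By Steps~1 and~2, $h=h_0+h_1$. Restricted to $SO(3)$, neither representation contains the five--dimensional one. By Frobenius reciprocity, neither occurs among the tracefree symmetric tensors on $\SS^3$. Thus, at $r=1$, a tracefree $O(2)$--invariant tensor of either type is determined by $P$.

By Step~3, the tracefree, divergence free, $O(2)$--invariant solutions of the two types form spaces of dimension at most one and four, respectively. The first contains
$$
\nabla^2\bigl(r^2/2+\log r\bigr)-\tfrac45g_Z,
$$
because $\Delta(r^2/2+\log r)=4$. This tensor has $P\to-4/5$ at infinity, so $h_0=0$. The second space consists of the tensors $\nabla^2u_v$, and the proof is complete.\qed

\section{Some Open Problems}

The construction of Section~\ref{sec5} needs at least one surgery, so it does not reach the simplest 5--manifolds.

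\begin{prob}
Is there a nontrivial Ricci soliton on $\SS^5$, or on $\SS^2\times\SS^3$?
\end{prob}

All our examples collapse along a Killing field without zeros. This cannot happen in dimension four, where a compact shrinking soliton has finite fundamental group and hence positive Euler characteristic. So the method says nothing on the following well known question.

\begin{prob}
Is every compact, simply connected, nontrivial Ricci soliton of dimension four K\"ahler?
\end{prob}

\end{document}
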